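\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\tr}{\text{\rm tr}}
\newcommand{\van}{\text{\rm van}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sect}[1]{\bigskip\bigskip\centerline{\bf #1}\bigskip\noindent}
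\newcommand{\para}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip\noindent{\it Proof.} }

\begin{document}
\title[Arithmetic monodromy in small codimension]
{Arithmeticity of the monodromy of\\
families of hypersurfaces of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Consider an arbitrary algebraic family of smooth hypersurface sections of
large degree $d$ of a smooth projective variety of dimension $n+1$. Assume
that its codimension in the linear system is at most
$\varepsilon d^{n+1}$, a fixed fraction of the dimension. We show that the
monodromy group has finite index in the isometry group of the
transcendental part of the vanishing cohomology lattice. The order of the
bound is optimal. The proof uses a degeneration of the ambient variety into
many toric pieces of bounded size, together with infinitesimal Hodge theory.
\end{abstract}
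\maketitle

\centerline{\bf Introduction}

\bigskip\noindent
The Noether-Lefschetz theorem rests on the fact that the family of all
smooth hypersurfaces of a given degree has large monodromy. Lefschetz showed
that the monodromy representation on the vanishing cohomology is
irreducible. For hypersurfaces in a projective space, Beauville [4] deduced
from the work of Ebeling [12] and Janssen [14] the much stronger fact that
the monodromy group has finite index in the isometry group of the lattice.
In the study of algebraic cycles one meets special families of
hypersurfaces, and one would like to know how much of this remains true for
them.

Let $Y$ be a connected smooth complex projective variety of dimension
$n+1\ge 2$ with a very ample line bundle $\cO_Y(1)$. By a {\it family of
degree $d$} we mean a morphism from a connected smooth variety $T$ to the
open subset of $|\cO_Y(d)|$ parametrizing smooth hypersurfaces. Its {\it
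codimension} is that of the closure of the image. For a member $X$ of the
family, let
$$
H=H^n(X,\bQ)^{\van}
$$
be the orthogonal complement of $H^n(Y,\bQ)$, and let
$\Gamma\subset\Aut(H)$ be the image of $\pi_1(T)$.

Otwinowska and Saito [20] studied the hypersurfaces containing a fixed
subvariety $Z$. They proved that in large degree $\Gamma$ acts irreducibly
on the part of $H$ orthogonal to the components of $Z$, and Di Gennaro and
Franco [11] obtained the conjectured bound on the degree. Otwinowska [19]
used this irreducibility to show that Hodge loci of codimension $O(d^{n/2})$
come from algebraic cycles. In the opposite regime, Baldi, Klingler and
Ullmo [2] proved finiteness theorems for the families on which the Zariski
closure of $\Gamma$ drops. All these results concern the Zariski closure of
$\Gamma$. The basic problem about the group itself was posed, for any family
of projective manifolds, by Griffiths and Schmid.

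\para{0.1.~Question} [13].
Does $\Gamma$ have finite index in the group of integral points of its
Zariski closure?

\medskip
The answer is negative for general families of varieties [18], and even for
the Dwork pencil of quintic threefolds [6]. For hypersurfaces, the known
methods of computing $\Gamma$ apply to complete linear systems and other
explicit families, see for instance [3], [4], [8]. They require members with
prescribed singularities. An arbitrary subvariety of the linear system, even
a divisor, may be tangent to the discriminant or meet it along deep strata.
We show that the answer is nevertheless positive, on the transcendental
cohomology, for {\it every} family whose codimension is less than a fixed
fraction of the dimension of the linear system.

Let $H^{\tr}$ be the smallest rational Hodge substructure of $H$ whose
complexification contains $H^{n,0}$. For a nondegenerate subspace
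$V\subset H$, let $\bG(V)$ be the group ${\rm Sp}(V)$ if $n$ is odd and
${\rm SO}(V)$ if $n$ is even. We let it act as the identity on $V^{\perp}$.

\para{0.2.~Theorem.}
{\it There exist $\varepsilon>0$ and $d_0$, depending only on
$(Y,\cO_Y(1))$, with the following property. Let $X$ be a very general
member of a family of degree $d\ge d_0$ and of codimension at most
$\varepsilon d^{n+1}$. Then $\Gamma$ contains an arithmetic subgroup of
$\bG(H^{\tr})$.

Moreover, given $\eta>0$, one can choose $\varepsilon$ and $d_0$ so that
$\dim H/H^{\tr}\le\eta d^{n+1}$.}

\medskip
No assumption is made on the degree or on the singularities of the image of
$T$. The exponent $n+1$ cannot be improved, since $\dim|\cO_Y(d)|$ has this
order. The restriction to $H^{\tr}$ is also necessary: there are families of
codimension $O(d^n)$ for which Question (0.1) has a negative answer on the
whole of $H$, see (4.4). In the following cases the space $H^{\tr}$ can be
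identified.

\para{0.3.~Corollary.}
{\it For suitable $\varepsilon$ and $d_0$, and for any family of degree
$d\ge d_0$ and codimension $c$, the group $\Gamma$ induces a subgroup of
finite index of the isometry group of the integral lattice in

{\rm (i)} $H^1(X,\bQ)^{\van}$, if $n=1$ and $c\le\varepsilon d^2$;

{\rm (ii)} the part of $H^2(X,\bQ)^{\van}$ orthogonal to the divisor classes
of a very general member $X$, if $n=2$ and $c\le\varepsilon d^3$;

{\rm (iii)} the whole primitive cohomology of degree $n$, if $Y=\bP^{n+1}$
with its usual polarization and $c\le\varepsilon d^{\lceil n/2\rceil}$.}

\medskip
Assertion (iii) extends the finiteness of the index in Beauville's theorem
to all subvarieties of small codimension. For even $n$ its exponent is
optimal, because of the hypersurfaces containing a linear space of dimension
$n/2$.

To prove Theorem (0.4) we degenerate $Y$ into toric cells of bounded size,
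whose number has order $d^{n+1}$. This is the degeneration underlying Viro's
patchworking [23], and tropical degenerations were applied to complete
linear systems on toric surfaces in [8]. The limit of the family is general
on most cells, but on the others it can be arbitrarily singular. The main
new point is Proposition (1.7). It says that a controlled number of linear
conditions prevents any further degeneration outside the good cells, however
bad the limit is. A commutator argument from the theory of subdirect
products [7] then isolates single cells, and shows that $\Gamma$ contains
many arithmetic groups of bounded rank (2.4). Hodge theory shows that one
irreducible summand of $H$ is dominant and equals $H^{\tr}$, see (3.4) and
(3.5). The proof of (3.5) follows the method of [19]. We conclude with the
arithmeticity criterion of Benoist and Miquel [5].

\medskip
In Sect.~1 we construct the degeneration, and in Sect.~2 we compute its
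monodromy. Sect.~3 contains the Hodge-theoretic estimates and is independent
of the degeneration. In Sect.~4 we prove Theorem (0.4.2 below gives the
proof of) (0.2) and Corollary (0.3).

\medskip
All varieties are defined over $\bC$, and $d$ is always assumed large. We
put $N=n+1$. The letter $C$ denotes positive constants depending only on
$(Y,\cO_Y(1))$, which may change from line to line.

\sect{1. Degeneration into Toric Cells}
In this section we construct a degenerating arc in the family, and a large
space of perturbations of this arc whose singularities are under control.

\para{1.1.~Notation.}
Put $\cA^k=H^0(Y,\cO_Y(k))$. We shall often use the following standard fact.

\medskip\noindent
(1.1.1)\quad For a dominant morphism of connected smooth varieties, the
image of the fundamental group has finite index. For an open immersion the
index is $1$.

\medskip\noindent
So we may replace $T$ by the cone over a dense open subset of its image.
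From now on $T\subset\cA^d$ is a connected smooth locally closed cone of
codimension $c$, consisting of equations of smooth hypersurfaces.

Fix general $s_0,\dots,s_N\in\cA^1$. They define a finite morphism
$Y\to\bP^N$ of degree $\delta=\deg Y$, \'etale over $(1:0:\dots:0)$. Let
$y_1,\dots,y_\delta$ be the points of this fiber. The functions
$x_i=s_i/s_0$ are local coordinates at each $y_j$, and we trivialize
$\cO_Y(k)$ near $y_j$ by $s_0^k$.

\para{1.2.~Lemma.}
{\it For a vector bundle $\cE$ on $Y$ there is an integer $k_0$ such that
$$
H^0(Y,\cE(k))\to\textstyle\bigoplus_j\cE(k)/{\mathfrak m}_{y_j}^{l}\cE(k)
$$
is surjective whenever $l\ge k_0$ and $k\ge l+k_0$.}

\pf
On the blow-up of $Y$ at the $y_j$, let $h$ be the pull-back of the
hyperplane class and $e$ the exceptional divisor. Then $h$ and $h-e$ are
free, and their sum is ample. Apply Fujita's vanishing theorem ([16],
1.4.35) to the pull-back of $\cE$ twisted by $(k-l)h+l(h-e)$.

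\para{1.3.~Cells.}
Put $m=N+15$. Let $r$ be the largest multiple of $m$ with $r\le d-k_0$,
where $k_0$ is a constant large enough for the applications of (1.2) below.
For $a\in\bR^N$ write $|a|=\sum a_i$, and define
$$
\psi(a)=\max\Bigl\{0,\ M(r-1-|a|)+\sum_{0\le i<j\le N}\ \sum_{k=0}^{r/m}
|a_{i+1}+\dots+a_j-km|\Bigr\},
$$
where $M$ is an integer, large compared with $d$. This function is convex.
It is positive for $|a|\le r-1$, and it vanishes if $|a|\ge r$ and all
$a_i\ge-1$.

The hyperplanes $a_{i+1}+\dots+a_j=km$ cut the simplex
$\{a_i\ge0,\ |a|\le r-m\}$ into $(r/m-1)^N$ closed simplices, which we call
{\it cells}. This is the standard alcove triangulation, so each cell is $m$
times a unimodular simplex. For each cell $\sigma$ there are
$c_\sigma\in\bZ$ and $w_\sigma\in\bZ_{>0}^N$ such that
$$
\psi(a)\ge c_\sigma-\langle w_\sigma,a\rangle,\quad
\text{with equality if and only if }a\in\sigma.
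\leqno(1.3.1)
$$
The vectors $w_\sigma$ are pairwise distinct.

Put $\psi_k(a)=k\psi(a/k)$, which is an integer for $a\in\bZ^N$. By
convexity,
$$
\psi_k(a)+\psi(b)\ge\psi_{k+1}(a+b).
\leqno(1.3.2)
$$
Equality holds if and only if $\psi$ is affine on the segment $[a/k,b]$.
Together with (1.3.1) this gives two facts. If one of $a/k$, $b$ is interior
to a cell $\sigma$, equality holds exactly when the other lies in $\sigma$.
If equality holds and $(a+b)/(k+1)$ lies in a face $\tau$ of a cell, then
$a/k$ and $b$ lie in $\tau$.

Let $\tau$ be a face of dimension $l$ of a cell (possibly the cell itself).
Barycentric coordinates identify the Laurent polynomials in $z_1,\dots,z_N$
supported in $k\tau$ with the forms of degree $km$ in $Z_0,\dots,Z_l$. Those
supported in the relative interior correspond to the multiples of
$Z_0\cdots Z_l$. A polynomial $f$ supported in a cell is {\it nondegenerate}
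if, for each face $\tau$, its part $f_\tau$ supported in $\tau$ is such that
the $Z_i\,\partial f_\tau/\partial Z_i$ have no common zero in $\bP^l$. A
general $f$ is nondegenerate.

\para{1.4.~The limit of the family.}
By (1.2) we can choose $e_{j,a}\in\cA^d$, for $a\in\bZ_{\ge0}^N$ with
$|a|<r$, whose Taylor series modulo terms of degree $\ge r$ is $x^a$ at
$y_j$ and $0$ at the other points $y_{j'}$. Complete these to a basis of
$\cA^d$ by sections vanishing to order $r$ at all the $y_j$. For
$t\in\bC^*$, let $\phi_t$ be the automorphism of $\cA^d$ multiplying
$e_{j,a}$ by $t^{\psi(a)}$ and fixing the other basis vectors.

Take the closure of $\{(t,v):\phi_t(v)\in T\}$ in $\bC\times\cA^d$. Its
fiber over $t=0$ is nonempty, since $T$ is a cone. Let $T_0$ be an
irreducible component of this fiber. It has codimension $c$ in $\cA^d$.

Call a cell $\sigma$ {\it good} if the coordinates $v_{j,a}$
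($1\le j\le\delta$, $a\in\sigma$) are algebraically independent on $T_0$,
and let $\Sigma$ be the set of good cells. Disjoint cells involve disjoint
sets of coordinates. Hence a collection of pairwise disjoint cells which are
not good has at most $c$ members. Each cell meets a bounded number of
others, so

\medskip\noindent
(1.4.1)\quad at most $Cc$ cells are not good.

\medskip
Let $v^0$ be a general point of $T_0$. Then the polynomials
$$
f_{j,\sigma}=\textstyle\sum_{a\in\sigma}v^0_{j,a}z^a\qquad(\sigma\in\Sigma)
$$
are nondegenerate. In the above closure, choose an algebraic curve through
$(0,v^0)$ whose general point satisfies $t\ne0$ and $\phi_t(v)\in T$. On a
branch of it, $t$ is the $q$-th power of a local parameter. We rename this
parameter $t$ and multiply $\psi$ by $q$, which preserves the properties in
(1.3).

Let $\cO\subset\bC\{t\}$ be the discrete valuation ring of algebraic power
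series. We have obtained
$$
F=\phi_t(v(t))\in\cA^d\otimes\cO,\qquad v(0)=v^0,
$$
whose value $F_t$ belongs to $T$ for small $t\ne0$.

For $f\in\cA^{kd}\otimes\cO$, let $\sum_af_{j,a}x^a$ be its Taylor series at
$y_j$, and put
$$
\cR_k=\{f\in\cA^{kd}\otimes\cO:\ord_tf_{j,a}\ge\psi_k(a)\text{ for all }j,a\}.
$$
This is a free $\cO$-module of rank $\dim\cA^{kd}$. The {\it initial part}
of $f\in\cR_k$ is the collection of series
$$
\ini_jf=\textstyle\sum_a(t^{-\psi_k(a)}f_{j,a})|_{t=0}\,z^a.
$$
It vanishes if and only if $f\in t\cR_k$. We have $F\in\cR_1$, and the part
of $\ini_jF$ supported in $\sigma$ is $f_{j,\sigma}$.

Let $\bA_\sigma$ be the space of polynomials supported in the interior of
$\sigma$. Let $\Lambda\subset\cR_1$ be the submodule with basis
$t^{\psi(a)}e_{1,a}$, where $a$ runs over the interior lattice points of the
good cells. Since $\psi(a)>0$, such an element has initial part $z^a$ at
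$y_1$ and $0$ at the other points. Thus
$$
\Lambda/t\Lambda=\textstyle\prod_{\sigma\in\Sigma}\bA_\sigma.
\leqno(1.4.2)
$$

\para{1.5.~Differential operators.}
Let $\cD$ be the sheaf of differential operators of order $\le1$ on
$\cO_Y(d)$. It is an extension of the tangent bundle by $\cO_Y$ whose class
is proportional to $c_1(\cO_Y(1))$. As a vector bundle it is therefore
independent of $d$, and (1.2) applies to it uniformly.

Put $D=N+1$, $\vartheta_0=1$ and $\vartheta_i=x_i\partial/\partial x_i$. An
element of $H^0(Y,\cD(Dd))\otimes\cO$ has at $y_j$ an expansion
$\sum g_{j,i,a}x^a\vartheta_i$, where $a_i=-1$ is allowed in the terms
involving $\vartheta_i$ with $i\ge1$. Let $\cS$ be the submodule defined by
$$
\ord_tg_{j,i,a}\ge\psi_D(a)\quad\text{for all }j,i,a.
$$
Only finitely many of these conditions are nontrivial, so $\cS$ has full
rank. By (1.3.2), we have $\cS\cdot\cR_1\subset\cR_{D+1}$.

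Let $a$ be a lattice point of $D\sigma$ for some $\sigma\in\Sigma$. By
(1.2) there is a section $e$ of $\cD(Dd)$ whose expansion is $x^a\vartheta_i$
at $y_j$ and $0$ at the other points, up to terms with exponent $a'$
satisfying $|a'|>Dr$. Put
$$
\theta_{j,i,a}=t^{\psi_D(a)}e\in\cS.
$$
Since $\psi_D(a)>0=\psi_D(a')$, the extra terms do not contribute to the
initial part of $\theta_{j,i,a}f$ for $f\in\cR_1$.

If $a$ is interior to $D\sigma$, all its coordinates are positive, and we
choose $e$ divisible by $s_0\cdots s_N$. We then call $\theta_{j,i,a}$ an
{\it interior operator} of $\sigma$. In this case $x_l^{\pm1}e$ is again a
global section of $\cD(Dd)$. Adding $\pm1$ to one coordinate of $a$ gives a
point of $D\sigma$, because the linear forms defining the facets have
coefficients $0$ and $1$. Therefore
$$
(t^{-w_{\sigma,l}}x_l)^{\pm1}\,\theta_{j,i,a}\in\cS\qquad(1\le l\le N).
\leqno(1.5.1)
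$$

\para{1.6.~Lemma.}
{\it {\rm (i)} The submodule $\cS F\subset\cR_{D+1}$ contains a direct
summand $\cM$ of $\cR_{D+1}$ of corank at most $C(c+d^n)$.

{\rm (ii)} For $\theta\in\cS$ and $G\in\Lambda$ there is an $\cO$-linear
combination $\theta'$ of interior operators such that
$\theta G-\theta'F\in t\cR_{D+1}$.}

\pf
We filter by faces, as in [15]. Let $\tau$ be a face of dimension $l$ of a
good cell, and let $f_{j,\tau}$ be the part of $\ini_jF$ supported in
$\tau$. Here we let the $\vartheta_i$ act in the variables $z$. The
$\vartheta_if_{j,\tau}$ span the same space as the
$Z_i\,\partial f_{j,\tau}/\partial Z_i$. The latter form a regular sequence
of $l+1$ forms of degree $m$, so their ideal contains every form of degree
greater than $(l+1)(m-1)$. In particular it contains those of degree
$(D+1)m-l-1$. Multiplying by $Z_0\cdots Z_l$, we get:

\medskip\noindent
(1.6.1)\quad The $z^a\vartheta_if_{j,\tau}$, with $a$ in the relative
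interior of $D\tau$, span the polynomials supported in the relative interior
of $(D+1)\tau$.

\medskip
Let $K$ be the union of the $(D+1)\sigma$ for $\sigma\in\Sigma$. For $a$ as
in (1.6.1), the initial part of $\theta_{j,i,a}F$ vanishes at the points
other than $y_j$. By (1.3), the terms of $\ini_j(\theta_{j,i,a}F)$ with
exponent in $K$ are $z^a\vartheta_if_{j,\tau}$ and terms belonging to the
relative interiors of strictly larger faces. By (1.6.1) and descending
induction on $\dim\tau$, the coefficients with exponent in $K$ of the
initial part of an element of $\cS F$ can be prescribed arbitrarily. So, by
(1.4.1), the image of $\cS F$ in $\cR_{D+1}/t\cR_{D+1}$ has dimension at
least
$$
\delta\cdot\#(K\cap\bZ^N)\ge\delta\,(D+1)^Nd^N/N!-C(c+d^n).
$$
The rank of $\cR_{D+1}$ is $\delta(D+1)^Nd^N/N!+O(d^n)$. Lifting a basis of
the image gives (i).

For (ii) we may assume $G=t^{\psi(a)}e_{1,a}$ with $a$ interior to $\sigma$.
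By (1.3), the initial part of $\theta G$ is supported in the interior of
$(D+1)\sigma$. For an interior operator $\theta_{j,i,b}$ of $\sigma$, the
whole initial part of $\theta_{j,i,b}F$ is $z^b\vartheta_if_{j,\sigma}$,
placed at $y_j$. So (ii) follows from (1.6.1) with $\tau=\sigma$.

\medskip
For $\sigma\in\Sigma$, $R>1$ and $t\ne0$, put
$$
B_{\sigma,R,t}=\{y\in Y:s_0(y)\ne0,\ \
R^{-1}\le|t^{-w_{\sigma,l}}x_l(y)|\le R\ \text{ for all }l\}.
$$

\para{1.7.~Proposition.}
{\it There is a direct summand $\Lambda'$ of $\Lambda$ of corank at most
$C(c+d^n)$ with the following property. Let $G_1,\dots,G_p$ be a basis of
$\Lambda'$, and let $F_{t,u}$ be the value at $t$ of $F+\sum u_iG_i$. For
each bounded set of $u\in\bC^p$ there is an $R$ such that, for all small
$t\ne0$, the hypersurfaces $\{F_{t,u}=0\}$ are smooth outside
$\bigcup_{\sigma\in\Sigma}B_{\sigma,R,t}$.}

\pf
Choose a basis $(\theta^{(\beta)})$ of $\cS$ depending polynomially on $t$,
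and a hermitian metric on $\cO_Y(1)$. For $f\in\cA^d$ and $y\in Y$ put
$$
\|f\|_{t,y}=\max_\beta|(\theta^{(\beta)}_tf)(y)|.
$$
Since $\cS$ has full rank and $\cD(Dd)$ is globally generated, this is a
norm on the $1$-jets at $y$ for small $t\ne0$. Each $\theta\in\cS$ satisfies
$|(\theta_tf)(y)|=O(\|f\|_{t,y})$. In this proof the implied constants may
depend on the family, but not on $t$, $y$, $f$ or $R$.

The vector $((\theta^{(\beta)}_tf)(y))_\beta$ depends only on $t$, $y$ and
the $1$-jet of $f$ at $y$. So the corresponding points of projective space
lie in a closed subvariety of dimension at most $2N+1$. This subvariety is
disjoint from a general linear subspace of codimension $2N+2$. Hence there
are $\theta_1,\dots,\theta_{2N+2}\in\cS$ such that
$$
\|f\|_{t,y}=O\bigl(\max_\alpha|(\theta_{\alpha,t}f)(y)|\bigr).
\leqno(1.7.1)
$$

Apply (1.6)(ii) to each $\theta_\alpha$ and to a basis of $\Lambda$. We
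obtain $\cO$-linear maps $\theta'_\alpha$ and $\rho_\alpha$ on $\Lambda$,
with values in the span of the interior operators and in $\cR_{D+1}$
respectively, such that
$$
\theta_\alpha G=\theta'_\alpha(G)F+t\rho_\alpha(G).
$$
Put $\Lambda'=\bigcap_\alpha\rho_\alpha^{-1}(\cM)$. This is the kernel of a
map to the free module $(\cR_{D+1}/\cM)^{2N+2}$, so it is a direct summand
of corank at most $C(c+d^n)$. For $G\in\Lambda'$ we have
$$
\theta_\alpha G=\theta'_\alpha(G)F+t\,\theta''_\alpha F
\quad\text{for some }\theta''_\alpha\in\cS.
\leqno(1.7.2)
$$

Let $\theta$ be an interior operator of $\sigma$. By (1.5.1),
$$
|(\theta_tf)(y)|=O(R^{-1}\|f\|_{t,y})\quad\text{for }y\notin B_{\sigma,R,t}.
$$
Indeed, this is clear where $s_0\cdots s_N\ne0$, and it extends by
continuity. Combining it with (1.7.1) and (1.7.2), we find for $y$ outside
all the $B_{\sigma,R,t}$ and for bounded $u$
$$
\|F_{t,u}-F_t\|_{t,y}=O\bigl((R^{-1}+|t|)\,\|F_t\|_{t,y}\bigr).
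$$
Now $\|F_t\|_{t,y}>0$, because $F_t$ defines a smooth hypersurface. Hence
$\|F_{t,u}\|_{t,y}>0$ if $R$ is large and $t$ is small. This proves
Proposition (1.7).

\sect{2. Monodromy Supported in a Cell}
In this section we show that $\Gamma$ contains, up to finite index, the
monodromy groups of many disjoint Milnor fibers.

\para{2.1.~Local models.}
For $\sigma\in\Sigma$, let $\bA^\circ_\sigma\subset\bA_\sigma$ be the set of
$u_\sigma$ for which $f_{1,\sigma}+u_\sigma$ defines a smooth hypersurface
in the toric variety $\bP^N$ of $\sigma$. It is Zariski open and contains
$0$. Put $\Pi_\sigma=\pi_1(\bA_\sigma^\circ)$. Take a closed ball
$\cB_\sigma\subset\bA_\sigma$ so large that
$\pi_1(\cB_\sigma\cap\bA_\sigma^\circ)=\Pi_\sigma$.

The polynomials $u_\sigma$ vanish on the coordinate hyperplanes of $\bP^N$.
So all the hypersurfaces $\{f_{1,\sigma}+u_\sigma=0\}$ are smooth along
these hyperplanes and transversal to their intersections. For small
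$\kappa>0$, consider the compact domain
$$
\Omega_\sigma=\{|Z_0\cdots Z_N|\ge\kappa\|Z\|^{N+1}\}\subset(\bC^*)^N.
$$
For $u_\sigma\in\cB_\sigma$, it contains the singular points of the
hypersurface in its interior, and its boundary is transversal to the
hypersurface. Put
$$
M_\sigma(u_\sigma)=\{f_{1,\sigma}+u_\sigma=0\}\cap\Omega_\sigma.
$$
The boundaries of the $M_\sigma(u_\sigma)$ form a trivial bundle over the
ball $\cB_\sigma$. So $\Pi_\sigma$ acts on a smooth fiber $M_\sigma$ by
isotopy classes of diffeomorphisms fixing the boundary.

If the $M_\sigma$ are embedded disjointly in a hypersurface $X$, we can
extend these diffeomorphisms by the identity. This gives homomorphisms
$\rho_\sigma:\Pi_\sigma\to\Aut H_n(X,\bQ)$ with commuting images. We denote
their product by $\rho$, and identify homology with cohomology by Poincar\'e
duality.

\para{2.2.~Lemma.}
{\it There are a connected smooth variety $W$, a morphism
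$W\to\prod_{\sigma\in\Sigma}\bA_\sigma^\circ$ whose image has codimension at
most $C(c+d^n)$, and a member $X$ of the family containing disjoint copies
of the $M_\sigma$, such that $\rho(\pi_1(W))$ is contained in the monodromy
group of $T$. These copies lie in a ball of $Y$.}

\pf
By (1.4.2), the parameter $u$ of (1.7) runs over a linear subspace
$P=\Lambda'/t\Lambda'$ of $\prod\bA_\sigma$, of codimension at most
$C(c+d^n)$. Put $P^\circ=P\cap\prod\bA_\sigma^\circ$.

We first compute the monodromy along loops in $P^\circ$. Near $y_j$, use the
coordinates $z_l=t^{-w_{\sigma,l}}x_l$. By (1.3.1), the function
$t^{-c_\sigma}F_{t,u}/s_0^d$ of $(t,u,z)$ is holomorphic at $t=0$. Its value
there is $f_{1,\sigma}+u_\sigma$ if $j=1$, and $f_{j,\sigma}$ if $j>1$. For
small $t$, the set $B_{\sigma,R,t}$ consists of one copy of
$\{R^{-1}\le|z_l|\le R\}$ near each $y_j$. The copies with $j>1$ contain no
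singular point of $X_{t,u}=\{F_{t,u}=0\}$ for bounded $u$, because
$f_{j,\sigma}$ is nondegenerate.

Let $K$ be a compact subset of $P^\circ$. Enlarge the balls so that
$\cB=P\cap\prod\cB_\sigma$ contains $K$, and take $R$ as in (1.7) for $\cB$.
Choose the $\Omega_\sigma$ so that their interiors contain
$\{R^{-1}\le|z_l|\le R\}$. Let $\Omega_{\sigma,t}\subset Y$ be the copy of
$\Omega_\sigma$ near $y_1$. These sets are disjoint for small $t\ne0$, since
the $w_\sigma$ are distinct. Their boundaries are transversal to $X_{t,u}$
for $u\in\cB$.

By (1.7), the complements in $X_{t,u}$ of the interiors of the
$\Omega_{\sigma,t}$ are smooth compact manifolds with boundary for {\it all}
$u\in\cB$. They form a trivial bundle, since $\cB$ is convex. Over $K$, the
bundle of the $X_{t,u}\cap\Omega_{\sigma,t}$ extends smoothly to $t=0$,
where it becomes the bundle of the $M_\sigma(u_\sigma)$. The same holds for
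their boundaries over the whole of $\cB$. Consequently:

\medskip\noindent
(2.2.1)\quad For small $t\ne0$, the monodromy of $X_{t,u}$ along loops in
$K$ is given by $\rho$.

\medskip
We now find loops which lift to $T$. The series $F$ and $G_i$ are regular on
an \'etale neighborhood $(U,0)$ of $0\in\bA^1$, and we may assume $F_t\in T$
on $U\setminus\{0\}$. Let $\cW$ be an irreducible component of
$$
\{(t,u)\in(U\setminus\{0\})\times P:F_{t,u}\in T\}
$$
containing $\{u=0\}$. It has codimension at most $c$. The fiber over $0$ of
its closure has an irreducible component $W_0$ containing $u=0$. So $W_0$
meets $P^\circ$ and has codimension at most $c$ in $P$.

After a finite base change and normalization, this closure is smooth over
the base curve at the general point of a divisor dominating $W_0$. Removing
a closed subset, we get a smooth morphism to a curve with the following
properties. Its special fiber $W$ is connected and maps dominantly to
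$W_0\cap P^\circ$, and its other fibers map to $\cW$. Choose finitely many
loops generating $\pi_1(W)$, and a compact neighborhood $K\subset P^\circ$
of their images. By smoothness, these loops can be moved to every nearby
fiber. There they give loops in $T$, whose monodromy is computed by (2.2.1).
This proves Lemma (2.2).

\medskip
We write $\gamma_k(\Pi)$ for the $k$-th term of the lower central series of
a group $\Pi$. The second half of the next proof is a known argument on
subdirect products, see [7].

\para{2.3.~Lemma.}
{\it Let $W$ be a connected smooth variety with a morphism to
$\prod\bA_\sigma^\circ$ whose image has codimension $c'$. Let $\Pi_W$ be the
image of $\pi_1(W)$ in $\prod\Pi_\sigma$. For all but at most $2c'$ cells
$\sigma$, the intersection $\Pi_W\cap\Pi_\sigma$ contains $\gamma_k(\Pi')$
for some $k$ and some subgroup $\Pi'$ of finite index in $\Pi_\sigma$.}

\pf
For $I\subset\Sigma$, let $c(I)$ be the codimension of the image of $W$ in
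$\prod_{\sigma\in I}\bA_\sigma$. It is nondecreasing in $I$ and at most
$c'$. Start with the empty set, and adjoin one or two cells as long as this
increases $c(I)$. We arrive at a set $I$ with $\#I\le2c'$ such that
$c(I\cup\{\sigma,\tau\})=c(I)$ for all $\sigma,\tau$.

Fix $\sigma\notin I$. For $\tau\ne\sigma$, the coordinates of $\bA_\sigma$
are then algebraically independent over the subfield of $\bC(W)$ generated
by those of $\bA_\tau$. So a component of a general fiber of $W$ over its
image in $\bA_\tau$ dominates $\bA_\sigma$. Let $K_\tau$ be the kernel of
$\Pi_W\to\Pi_\tau$. By (1.1.1), its projection to $\Pi_\sigma$ has finite
index. Let $\Pi'$ be the intersection of these projections for
$\tau\ne\sigma$.

Enumerate the cells of $\Sigma\setminus\{\sigma\}$ as $\tau_1,\dots,\tau_k$.
Given $g_1,\dots,g_k\in\Pi'$, lift $g_i$ to $K_{\tau_i}$. The iterated
commutator of the lifts has trivial component in each $\Pi_{\tau_i}$, so it
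equals $[\dots[g_1,g_2],\dots,g_k]\in\Pi_\sigma$. Such elements generate
$\gamma_k(\Pi')$.

\para{2.4.~Proposition.}
{\it There are at least $(d/m)^N-C(c+d^n)$ mutually orthogonal nondegenerate
subspaces $L_\sigma\subset H$ such that $\Gamma$ contains an arithmetic
subgroup of each $\bG(L_\sigma)$. They have dimension $4$ if $n$ is odd, and
signature $(2,10)$ or $(10,2)$ if $n$ is even.}

\pf
Consider the singularity
$$
\begin{aligned}
A_4&:\ \xi_1^5+\xi_2^2+\dots+\xi_N^2&&\text{if $n$ is odd},\\
E_{12}&:\ \xi_1^7+\xi_2^3+\xi_3^2+\dots+\xi_N^2&&\text{if $n$ is even}.
\end{aligned}
$$
Its Milnor lattice is unimodular, with the stated rank or signature. Its
monodromy group has finite index in the isometry group of this lattice, by
A'Campo [1] in the first case and Pinkham [21] in the second (see also
[12]).

The space $\bA_\sigma$ consists of the products of $Z_0\cdots Z_N$ with the
forms of degree $14$. These realize every $13$-jet at a point of the torus,
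and those with zero $13$-jet have no other base point in the torus. The
above singularities are $13$-determined. So, by Bertini's theorem, some
$f_{1,\sigma}+u_\sigma$ has such a singularity and no other singular point,
and $\bA_\sigma$ induces a versal deformation of it. We may assume that this
$u_\sigma$ is interior to $\cB_\sigma$.

The Milnor fiber embeds in $M_\sigma$, hence in the hypersurface $X$ of
(2.2). Its rational homology $L_\sigma$ injects into $H_n(X,\bQ)$, being
nondegenerate. It lies in $H$, because $M_\sigma$ lies in a ball of $Y$. The
$L_\sigma$ are orthogonal since the $M_\sigma$ are disjoint. By the
Picard-Lefschetz formula, there is a subgroup $\Pi^0\subset\Pi_\sigma$ such
that $\rho_\sigma(\Pi^0)$ is an arithmetic subgroup of $\bG(L_\sigma)$.

By (2.2) and (2.3), for all but $C(c+d^n)$ good cells, $\Gamma$ contains a
term of the lower central series of $\rho_\sigma(\Pi^0\cap\Pi')$. The latter
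group is a lattice in a simple Lie group of real rank $2$. By Kazhdan's
property (T), it is finitely generated with finite abelianization. So all
terms of its lower central series have finite index. The assertion now
follows from (1.4.1).

\sect{3. Hodge-Theoretic Estimates}
In this section we show that in any splitting of the variation of Hodge
structure one summand is small, and that a small summand carries no
holomorphic form.

\para{3.1.~Negligible quantities.}
Throughout this section we consider a sequence of families with $d\to\infty$
and $c=o(d^N)$. A quantity is {\it negligible} if it is $o(d^N)$ along the
sequence. Put $\cK^k=H^0(Y,K_Y(k))$.

Fix a flag of subvarieties of $Y$, smooth at its point. It defines a
valuation $\nu$ with values in $\bZ^N$ on the nonzero sections of any line
bundle. For a space $P$ of sections, the set $\nu(P)$ of values has $\dim P$
elements. There is a convex body $\Delta$ of volume $\delta/N!$ such that
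$\nu(\cA^k)\subset k\Delta$, see [17], Sections 1 and 2. Thus $\nu(\cA^k)$
contains all but $o(k^N)$ of the lattice points of $k\Delta$.

Let $k$ and $l$ have the same order of magnitude as $d$. A lattice point of
$(k+l)\Delta$ at distance at least $\theta d$ from the boundary is a sum of
lattice points of $k\Delta$ and $l\Delta$ in at least $\kappa d^N$ ways,
where $\kappa>0$ depends on $\theta$ but not on $d$. This gives the
following.

\medskip\noindent
(3.1.1)\quad If two sets of lattice points have negligible complements in
$k\Delta\cap\bZ^N$ and $l\Delta\cap\bZ^N$, then their sum has negligible
complement in $(k+l)\Delta\cap\bZ^N$.

\medskip\noindent
(3.1.2)\quad If $P\subset\cA^k$ and $Q\subset\cA^l$ (resp.\ $Q\subset\cK^l$)
have negligible codimension, then so does $PQ$ in $\cA^{k+l}$ (resp.\
$\cK^{k+l}$).

\medskip\noindent
The case of $\cK^l$ is reduced to that of $\cA^l$ by multiplying with a
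fixed nonzero section of some $K_Y(k_1)$, which has negligible cokernel. The
bounds depend on $P$ and $Q$ only through their codimensions.

\para{3.2.~Residues.}
Let $X=\{F=0\}$ be smooth. The exact sequences
$$
0\to\Omega_X^{p-1}(-d)\to\Omega_Y^p|_X\to\Omega_X^p\to0
$$
give connecting maps
$$
\partial:H^q(\Omega_X^p(k+d))\to H^{q+1}(\Omega_X^{p-1}(k)),
$$
which commute with multiplication by sections of $\cO_Y(l)$. By Serre
vanishing on $Y$, they are surjective for $k\ge d/2$, and so is the residue
map $\cK^{k+d}\to H^0(\Omega_X^n(k))$. We omit the residue map from the
notation.

We recall three facts from Griffiths' theory ([24], Ch.~6). First,
$\partial^q(\cK^{(q+1)d})=H^{n-q,q}$. Second, the derivative of the period
map in the direction $B\in\cA^d$ acts on $H^{n-q,q}$ by
$\xi\mapsto\partial(B\xi)$, up to a nonzero constant. Third, let
$\lambda\in H\otimes\bC$, and let $\gamma$ be the tube in $Y\setminus X$
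over a cycle dual to $\lambda$. Then $\lambda$ has type $(n,0)$ if and only
if
$$
\int_\gamma\omega/F^n=0\quad\text{for all }\omega\in\cK^{nd}.
\leqno(3.2.1)
$$

Now suppose that $H=H_1\oplus H_2$ is a decomposition of variations of Hodge
structure over a finite \'etale cover of $T$. Let $E\subset\cA^d$ be the
tangent space of $T$ at $F$. Choose a decomposition $\cK^d=U_1\oplus U_2$
such that $U_i$ maps onto $H_i^{n,0}$. Let $\pi$ denote the projections to
$U_1$ and to $H_1$. For $A,B\in\cA^a$ define
$$
\Phi_{A,B}:\cK^{d-a}\to\cK^{d+a},\qquad Q\mapsto A\,\pi(BQ)-B\,\pi(AQ).
$$

\para{3.3.~Lemma.}
{\it For $1\le a\le d/2$, the rank of $\Phi_{A,B}$ is at most $Ca^N+o(d^N)$,
uniformly in $A$ and $B$.}

\pf
The space $\cG=\{G\in\cA^{d-a}:GA,\,GB\in E\}$ has codimension at most $2c$.
Put
$$
\xi=\partial(\Phi_{A,B}(Q))\in H^1(\Omega_X^{n-1}(a-d)).
$$
The projection $\pi$ commutes with the derivative of the period map in the
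directions of $E$. So for $G\in\cG$,
$$
G\xi=\pi\,\partial(GA\cdot BQ)-\pi\,\partial(GB\cdot AQ)=0.
$$
By Serre duality, $\xi$ is a linear form on $H^{n-1}(\Omega_X^1(d-a))$ which
vanishes on $\cG\cdot H^{n-1}(\Omega_X^1)$. The map $\partial^{n-1}$ is
surjective from $\cK^{(n+1)d-a}$ to the former space, and it sends
$\cG\cK^{nd}$ into the latter. By (3.1.2), the classes $\xi$ lie in a space
of negligible dimension.

The kernel of $\partial$ on $\cK^{d+a}$ has dimension at most
$h^0(K_Y(a))+h^0(\Omega_Y^n|_X(a))$. This is at most $Ca^N$, since
$H^1(Y,\Omega_Y^n(a-d))=0$. The lemma follows.

\para{3.4.~Proposition.}
{\it For a decomposition as in {\rm (3.2)}, $\min(\dim H_1,\dim H_2)$ is
negligible.}

\pf
Fix $\beta\in(0,1)$ and a large integer $p$. Put
$a=\lfloor\beta d/p\rfloor$ and $b=pa$. Let $\cP\subset\cA^b$ be the set of
products of $p$ nonzero elements of $\cA^a$. We have
$$
\Phi_{A,B}(Q)/AB=\pi(BQ)/B-\pi(AQ)/A.
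$$
For $A,B\in\cP$, pass from $A$ to $B$ by changing one factor at a time. By
(3.3), the rank of $\Phi_{A,B}$ is at most
$$
e=(Cp^{1-N}+o(1))\,d^N.
$$

Choose $A_0,B_0\in\cP$ whose divisors have no common component, and put
$$
W_i=\{Q\in\cK^{d-b}:A_0Q\in U_i\}.
$$
If $\Phi_{A_0,B_0}(Q)=0$, then $\pi(A_0Q)$ is divisible by $A_0$, and hence
$Q\in W_1+W_2$. Exchanging the two indices only changes the sign of $\Phi$.
So we may assume
$$
\dim W_1\ge(\dim\cK^{d-b}-e)/2.
$$

Let $B\in\cP$. If $Q\in W_1$ and $\Phi_{A_0,B}(Q)=0$, then $BQ\in U_1$.
Hence $w+\nu(B)\in\nu(U_1)$ for all but at most $e$ elements $w$ of
$\nu(W_1)$. Averaging over $w$, we obtain
$$
\dim U_1\ge(1-e/\dim W_1)\cdot\#\nu(\cP).
$$
By (3.1.1), $\#\nu(\cP)=(\beta^N+o(1))\dim\cK^d$. Let $d\to\infty$, then
$p\to\infty$, and then $\beta\to1$. Since $N\ge2$, we conclude that the
larger of $U_1$ and $U_2$ has negligible codimension in $\cK^d$.

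Suppose that it is $U_1$. Then $H_1^{n-q,q}$ contains $\partial^q(E^qU_1)$,
which has negligible codimension in $H^{n-q,q}$ by (3.1.2). So $\dim H_2$ is
negligible. This proves Proposition (3.4).

\medskip
In the next proof, the repeated differentiation of the periods is an idea of
Otwinowska [19].

\para{3.5.~Proposition.}
{\it Let $H'\subset H$ be a subvariation of Hodge structure of negligible
rank over a finite \'etale cover of $T$. Then $H'^{\,n,0}=0$ for all but
finitely many terms of the sequence.}

\pf
Suppose that $\lambda\in H'^{\,n,0}$ is nonzero. Locally on $T$, the
condition that its flat transport has type $(n,0)$ is given by at most
$\dim H'$ equations. So (3.2.1) holds, with a fixed cycle $\gamma$, for all
$F$ in a complex submanifold $\cN\subset\cA^d$ of negligible codimension. In
this proof $E$ denotes the tangent space of $\cN$ at $F$. Put
$e=\lfloor d/10\rfloor$. We first find a nonzero $G\in\cA^e$ such that
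$$
G\cK^k\subset E\cK^{k+e-d}\quad\text{for all }k\ge3d/2.
\leqno(3.5.1)
$$

Let $S=\bC[s_0,\dots,s_N]$, and fix $k_1$ such that
$\cK^k=S_{k-k_1}\cK^{k_1}$ for $k\ge k_1$. Put $l=\lfloor3d/2\rfloor$, and
let $W\subset(\cK^l)^*$ be the annihilator of $E\cK^{l-d}$. The space
$S_iW\subset(\cK^{l-i})^*$ annihilates $E\cK^{l-d-i}$. By (3.1.2), its
dimension is negligible for $i\le3d/8$. As a quotient of $S\otimes W$, the
module $SW$ has a basis of standard monomials, which is closed under
division. Write each monomial of $S$ as $\mu_1^4\mu_2$, where the exponents
of $\mu_2$ are less than $4$. This gives
$$
\dim S_kW\le4^{N+1}\max_{i\le k/4}\dim S_iW.
$$
Hence $S_{l-e-k_1}W$ has negligible dimension. Since $\dim\cK^{k_1}$ is
fixed, this space annihilates $G\cK^{k_1}$ for some nonzero $G\in\cA^e$.
Then $W$ annihilates $G\cK^{l-e}$, and (3.5.1) follows.

The last condition is linear in $G$. After replacing $\cN$ by a nonempty
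open subset, we may choose $G$ holomorphically in $F$. We claim that on
$\cN$, for all $i\ge0$,
$$
\int_\gamma G^{2i}\omega/F^{n+i}=0\quad
\text{for all }\omega\in\cK^{(n+i)d-2ie}.
\leqno(3.5.2)
$$
For $i=0$ this is (3.2.1). Assume it for $i$, and differentiate in a
direction $B\in E$. In the resulting identity take $\omega=G\omega'$. The
term containing the derivative of $G$ vanishes by (3.5.2), and there remains
$$
\int_\gamma G^{2i+1}B\omega'/F^{n+i+1}=0.
$$
Since $(n+i+1)d-2(i+1)e\ge3d/2$, the inclusion (3.5.1) now gives (3.5.2) for
$i+1$.

Fix $F\in\cN$ and a general $A\in\cA^{d-2e}$, and consider the hypersurfaces
$F+tG^2A=0$ for $t\in\bC$. Expanding $(F+tG^2A)^{-n}$ in $t$ and using
(3.5.2), we see that $\lambda$ keeps type $(n,0)$ for small $t$. By analytic
continuation, so do all its flat transports along this pencil.

All members of the affine space $F+G^2\cA^{d-2e}$ are smooth along $G=0$.
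Outside this divisor, $G^2\cA^{d-2e}$ separates $2$-jets at one point and
$1$-jets at two points. So the members which are neither smooth nor
one-nodal have codimension at least $2$, and our line avoids them. By the
Picard-Lefschetz formula, each local monodromy changes $\lambda$ by a
multiple of a real class. This difference has type $(n,0)$, so it is zero.

Thus $\lambda$ is invariant under the monodromy of the pencil. By the global
invariant cycle theorem [9], it is the restriction of a holomorphic $n$-form
on a smooth compactification of the total space. The total space is
birational to $Y$, so $\lambda$ comes from $H^n(Y,\bC)$. This contradicts
$0\ne\lambda\in H\otimes\bC$, and proves Proposition (3.5).

\sect{4. Arithmeticity}
In this section we pass from the small arithmetic groups of Section 2 to a
large one, and prove the results stated in the Introduction.

We use the following theorem of Benoist and Miquel [5], which extends
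results of Raghunathan, Venkataramana and Oh. In a simple real algebraic
group of real rank at least $2$, a discrete Zariski dense subgroup is a
lattice as soon as it contains a lattice of the unipotent radical of a
proper parabolic subgroup.

\para{4.1.~Proposition.}
{\it Let $\Gamma$ be a group of isometries of $H$ which preserves a lattice,
acts semisimply, and has connected Zariski closure. Assume that it contains
an arithmetic subgroup of $\bG(L)$, where $L$ is a nondegenerate subspace
with the dimension or signature given in {\rm (2.4)}. Let $V$ be the span of
$\Gamma L$. Then $V$ is nondegenerate, and $\Gamma$ contains an arithmetic
subgroup of $\bG(V)$.}

\pf
Identify the Lie algebra of $\bG(H)$ with ${\rm Sym}^2H$ or $\bigwedge^2H$,
and denote the product by a dot in both cases. It decomposes as
$$
L\cdot L\ \oplus\ L\otimes L^\perp\ \oplus\ L^\perp\cdot L^\perp.
$$
These are the isotypic components for the action of $L\cdot L$, of adjoint,
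standard and trivial type. The Lie algebra $\fg$ of the Zariski closure of
$\Gamma$ contains $L\cdot L$ by Borel's density theorem. So
$$
\fg=L\cdot L\ \oplus\ L\otimes B\ \oplus\ {\mathfrak h},
$$
where $B\subset L^\perp$ is stable under
${\mathfrak h}\subset L^\perp\cdot L^\perp$. Hence $V=L\oplus B$. For
$v,v'\in L$ and $b,b'\in B$ we have
$$
[v\cdot b,\,v'\cdot b']\equiv\pm\langle v,v'\rangle\,b\cdot b'
\mod L\cdot L,
$$
and therefore $V\cdot V\subset\fg$. The radical of $V$ has a $\Gamma$-stable
complement in $V$. This complement contains $(L\cdot L)V=L$, so it equals
$V$. Thus $V$ is nondegenerate, and the Zariski closure of $\Gamma$ contains
$\bG(V)$. The group $\Gamma_1=\Gamma\cap\bG(V)$ is infinite and normal in
$\Gamma$. Hence it is Zariski dense in the almost simple group $\bG(V)$.

We may assume $V\ne L$. From now on orthogonal complements are taken in $V$.
Choose a nonzero isotropic vector $e\in L$, which exists in the orthogonal
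case by Meyer's theorem. Let $U$ be the unipotent radical of the stabilizer
of $\bQ e$ in $\bG(V)$. Its abelianization is $e^\perp/\bQ e$. Let $W/\bQ e$
be the subspace spanned by the image of $\Gamma_1\cap U$. Then $W$ contains
$L\cap e^\perp$, and it is stable under the elements of $\Gamma_1$ fixing
$e$. We claim that $W=e^\perp$.

Suppose not. For $g\in\bG(V)$ with $gL\not\subset e^\perp$, put
$A=gL\cap e^\perp$, and consider the following Zariski open conditions on
$g$:

\smallskip
(a) $A$ is not orthogonal to $W$;

(b) $A$ is not contained in $W$;

(c) in the orthogonal case, $A$ is nondegenerate.

\smallskip\noindent
Condition (a) holds for $g=1$. Condition (b) holds for some $g$ fixing $e$,
because the stabilizer of $e$ acts irreducibly on $e^\perp/\bQ e$. Condition
(c) holds if the projection of $g^{-1}e$ to $L$ is not isotropic, which can
be arranged since $V\ne L$. So some $g\in\Gamma_1$ satisfies all three.

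The group $\Gamma_1$ contains an arithmetic subgroup of $\bG(gL)$. In the
symplectic case, it therefore contains a nontrivial transvection along each
nonzero vector of $A$. In the orthogonal case, $A$ is indefinite of
dimension $11$, and $\Gamma_1$ contains a Zariski dense subgroup of
$\bG(A)$. All these elements fix $e$, so they preserve $W$. In both cases
(a) then implies $A\subset W$. This contradicts (b), and proves the claim.

It follows that $\Gamma_1\cap U$ is a lattice in $U(\bR)$. The group
$\bG(V)(\bR)$ is simple of real rank at least $2$. By the theorem of Benoist
and Miquel, $\Gamma_1$ is a lattice in it. Since $\Gamma_1$ is contained in
an arithmetic subgroup, it has finite index there. This proves Proposition
(4.1).

\para{4.2.~Proof of Theorem (0.2).}
If the theorem were false, there would be a sequence of counterexamples with
$d\to\infty$ and $c=o(d^N)$, for some fixed $\eta$. So we may use Section 3.
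Pass to the finite \'etale cover of $T$ on which the Zariski closure of
$\Gamma$ becomes connected. The action on $H$ is semisimple by Deligne [9].

Apply (4.1) to the subspaces $L_\sigma$ of (2.4). We obtain nondegenerate
$\Gamma$-stable subspaces $V_\sigma\supset L_\sigma$ such that $\Gamma$
contains an arithmetic subgroup of $\bG(V_\sigma)$. This subgroup acts
absolutely irreducibly on $V_\sigma$ and trivially on $V_\sigma^\perp$. So
$V_\sigma$ is an isotypic component of $H$, and any two of the $V_\sigma$
are equal or orthogonal. The algebra ${\rm End}(H)^\Gamma$ carries a Hodge
structure compatible with its product [9], and its central idempotents have
type $(0,0)$. Hence each $V_\sigma$ is a subvariation of Hodge structure.

By (2.4), the sum of the $V_\sigma$ has dimension at least $\kappa d^N$ for
a fixed $\kappa>0$. Suppose that, along a subsequence, they all have
dimension at most $\kappa d^N/3$. Then some partial sum has dimension
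between $\kappa d^N/3$ and $2\kappa d^N/3$, which contradicts (3.4). So one
of them, say $V$, has dimension greater than $\kappa d^N/3$. By (3.4) again,
$\dim V^\perp$ is negligible.

By (3.5), $V\otimes\bC$ contains $H^{n,0}$. Thus $0\ne H^{\tr}\subset V$. At
a very general point, every rational Hodge substructure is stable under a
subgroup of finite index of $\Gamma$ ([10], Prop.~7.5). Hence $H^{\tr}=V$.
So both assertions of the theorem hold for almost all terms of the sequence.
This contradiction proves Theorem (0.2).

\para{4.3.~Proof of Corollary (0.3).}
The space $V$ of (4.2) is the only isotypic component of dimension greater
than $\frac12\dim H$, so it is stable under the whole monodromy group. If
$n=1$ then $H^{\tr}=H$, and this gives (i). Assertion (ii) follows from the
Lefschetz theorem on $(1,1)$-classes.

For (iii), suppose that $H'=(H^{\tr})^\perp$ is nonzero. We must show that
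$c\ge d^{\lceil n/2\rceil}/C$. This is a Hilbert function argument of the
kind used in [19]. Let $S$ be the homogeneous coordinate ring of
$\bP^{n+1}$, and let $R$ be the Jacobian ring of $F$. It is Gorenstein with
socle in degree $(n+2)(d-2)$, and $H^{n-q,q}=R_{(q+1)d-n-2}$. We use the
following consequence of Macaulay's theorem:

\medskip\noindent
(4.3.1)\quad For a homogeneous ideal $I$, the ratio $\dim(S/I)_k/\dim S_k$
is nonincreasing in $k$.

\medskip
Let $q$ be minimal with $H'^{\,n-q,q}\ne0$, and put $p=n-q$. Then $q\ge1$,
and $p\ge\lceil n/2\rceil$ by Hodge symmetry. Let $E\subset S_d$ be the
tangent space of $T$. The subvariation $H^{\tr}$ contains $R_{qd-n-2}$,
hence also $E^2R_{qd-n-2}$. So
$$
\dim H'^{\,p-1,q+1}\le\dim(S/E^2S)_{(q+2)d-n-2}.
$$
To bound the right side, write a monomial of degree $(q+2)d-n-2$ as
$\mu_1^2\mu_2$ with $\mu_2$ square-free. Then $\deg\mu_1\ge d$. If the
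monomial is not in the initial ideal of $E^2S$, then $\mu_1$ is not in that
of $ES$. By (4.3.1) there are at most $Cc$ such monomials.

Choose a nonzero $P\in H'^{\,p,q}$, and let $I\subset S$ be its annihilator
in $R$. Since $EP\subset H'^{\,p-1,q+1}$, we get
$$
\dim(S/I)_d\le Cc.
\leqno(4.3.2)
$$
The ring $S/I$ is Gorenstein with socle in degree $s=(p+1)d-n-2$. Put
$j=\lfloor d/(2n+4)\rfloor$. Suppose that the zero locus of $I_j$ in
$\bP^{n+1}$ has dimension less than $p$. Since $I$ contains the Jacobian
ideal, it then contains a regular sequence of $n+2-p$ forms of degree $j$
and $p$ forms of degree $d-1$. This forces $s\le(p+\frac12)d$, which is
false. So the zero locus has dimension at least $p$, and
$$
\dim(S/I)_{s-j}=\dim(S/I)_j\ge\binom{j+p}{p}.
$$
As $d\le s-j\le(n+1)d$, (4.3.1) gives $\dim(S/I)_d\ge d^p/C$. Together with
(4.3.2), this proves Corollary (0.3).

\para{4.4.~Examples.}
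(i) The number $\varepsilon$ cannot be arbitrary. In $\bP^{n+1}$, consider
the hypersurfaces invariant under $x_0\mapsto-x_0$. Their codimension is
asymptotic to half the dimension of the linear system. Both eigenspaces of
the involution contain holomorphic forms, so the monodromy on $H^{\tr}$ is
reducible.

\smallskip
(ii) The monodromy on the whole of $H$ need not be arithmetic. Let $Y=\bP^6$
and assume that $5$ divides $d$. Let $f_u(x_0,\dots,x_4)$ be the pull-back
of the Dwork pencil of quintics by a general endomorphism of $\bP^4$ given
by forms of degree $d/5$. The smooth hypersurfaces
$$
X=\{f_u+x_6B=0\},\qquad\deg B=d-1,
$$
form a family of codimension $O(d^5)$. The section of $X$ by $x_6=0$ is a
cone over $X'=\{f_u=0\}$. It induces a morphism of local systems
$H^3(X',\bQ)(-1)\to H^5(X,\bQ)$.

This morphism is injective. Indeed, take for $x_6B$ a binary form in
$x_5,x_6$ equivalent to the Fermat form. Then $X$ contains $d$ cones over
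$X'$, which are permuted by automorphisms, so the corresponding morphisms
have the same kernel. The difference of two of them is injective by the
decomposition of Shioda and Katsura [22].

So $H$ contains the rank $4$ local system of the Dwork pencil. Its monodromy
is Zariski dense and of infinite index in ${\rm Sp}_4(\bZ)$ by [6]. A
surjective homomorphism of $\bQ$-groups maps arithmetic subgroups to
arithmetic subgroups. Hence $\Gamma$ is not arithmetic.

\end{document}
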